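# Counterexamples to the Beilinson–Hodge conjecture, and its strength over $\overline{\mathbb Q}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Beilinson–Hodge conjecture predicts that every Hodge class in $H^n(U,\mathbb Q(n))$ of a smooth complex variety comes from $CH^n(U,n)_{\mathbb Q}$. We disprove it for every $n\ge2$, and we disprove its Tate analogue over finitely generated fields. For $n\geq 3$ it fails on a basis of Zariski open sets of every smooth variety of dimension at least $n$. Over $\overline{\mathbb Q}$, we prove that the conjecture is equivalent to injectivity of the regulator on $H^i_M(X,\mathbb Q(n))$ for all $i\le n+1$. It therefore implies Beilinson–Soulé vanishing and rigidity. The equivalence rests on a realization theorem: every connective geometric motive, after twisting, is a direct summand of the motive of a smooth affine variety.

## 1. Introduction

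The central questions about the regulator from higher Chow groups to Deligne–Beilinson cohomology concern its image and its kernel. The regulator is multiplicative; see Lima-Filho [LF] for a proof using currents. Consequently it kills products of two homologically trivial classes. This paper shows that such elements of the kernel obstruct the expected description of the image.

For a smooth variety $U$ over a subfield of $\mathbb C$, put
$$H^i_M(U,n)=CH^n(U,2n-i)\otimes\mathbb Q,\qquad \mathrm{Hdg}^n(U)=\mathrm{Hom}_{\rm MHS}\big(\mathbb Q(-n),H^n(U_{\mathbb C},\mathbb Q)\big).$$
The second group is the space of logarithmic $n$-forms with periods in $(2\pi i)^n\mathbb Q$.

**Beilinson–Hodge conjecture, $\mathrm{BH}_n(U)$.** The cycle map $\mathrm{cl}:H^n_M(U,n)\to \mathrm{Hdg}^n(U)$ is surjective.

The **Beilinson–Tate conjecture** asserts that
$$H^n_M(U,n)\otimes\mathbb Q_\ell\to H^n_{\text{ét}}(U_{\bar K},\mathbb Q_\ell(n))^{\mathrm{Gal}(\bar K/K)}$$
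is surjective for $U$ smooth over a finitely generated field $K$. See [AS1, Introduction] for both statements in characteristic zero.

### Previous results

Beilinson [Be] conjectured surjectivity onto Hodge classes for all the groups $CH^r(U,m)$. Jannsen [Ja, 9.11] found counterexamples with $r>m=1$, and de Jeu and Lewis [dJL] found them for all $r>m>0$. As they explain, this leaves two cases: $m=0$, which is the Hodge conjecture, and $r=m$, which is the conjecture above. To my knowledge, all previous results on the case $r=m$ support it.

- It holds for $n\le1$.
- Asakura and Saito proved it for sufficiently general open complete intersections [AS1, AS2].
- Arapura and Kumar proved both versions for semiabelian varieties and products of curves [AK].
- Chatzistamatiou [Ch] proved $\mathrm{BH}_2(U)$ when a smooth compactification $X$ has $CH_0(X)_{\mathbb Q}=\mathbb Q$. When $H^1(X)=0$, he reduced $\mathrm{BH}_2$ for open subsets of $X$ to the generic point. He asked what happens when $H^1(X)\ne0$.
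- M. Saito [Sa] deduced the conjecture over $\overline{\mathbb Q}$ from the Hodge conjecture together with injectivity of regulators for smooth projective varieties over $\overline{\mathbb Q}$.

### New results

**Theorem A.** *Let $t\in\mathbb C$ be transcendental, and consider the smooth affine surface and the form*
$$S=\{(x,y,w)\in\mathbb A^3:\ y^2=x^3+x+1,\ \ xw-y+t\neq0\},\qquad \omega=\frac{dx\wedge dw}{xw-y+t}.$$
*Then $\omega$ is a nonzero element of $\mathrm{Hdg}^2(S)$, but $\mathrm{cl}:H^2_M(S_{\mathbb C},2)\to\mathrm{Hdg}^2(S)$ is zero.*

*For all $d\ge n\ge2$, $\mathrm{BH}_n$ fails for a smooth affine complex $d$-fold defined over $\mathbb Q(t)$. For the same $(d,n)$, the Beilinson–Tate conjecture fails over every finitely generated field that is neither finite nor global, for every $\ell$ different from the characteristic.*

**Theorem B.** *Let $X$ be a smooth connected complex variety of dimension $d\ge n$. Suppose that $n\ge3$, or that $n=2$ and a smooth compactification of $X$ has $H^1\neq0$. Then the affine open subsets for which $\mathrm{BH}_n$ fails form a basis of the Zariski topology of $X$.*

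Together with [Ch, §2.5], this answers Chatzistamatiou's question. For $X$ smooth projective of dimension at least two, $\mathrm{BH}_2$ holds for all open subsets if and only if $H^1(X)=0$ and it holds at the generic point.

**Theorem C.** *There is an explicit family of smooth affine rational threefolds $T_t$, for $t\in\mathbb C\setminus\{0,-1\}$, with mixed Tate motives, such that the Beilinson–Hodge conjecture holds for $T_t$ if and only if $t$ is algebraic.*

By Saito's theorem, no counterexample is expected over $\overline{\mathbb Q}$. The next theorem determines what the conjecture says there.

**Theorem D.** *For an algebraically closed field $k\subset\mathbb C$, the following are equivalent.*

1. *$\mathrm{BH}_n(U)$ holds for all $n$ and all smooth affine $U/k$.*
2. *The regulator is injective on $H^{n+1}_M(X,n)$ for all $n$ and all smooth $X/k$.*
3. *The regulator is injective on $H^i_M(X,n)$ for all $i\le n+1$ and all smooth $X/k$.*

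This is a Hodge-theoretic counterpart of the theorem that the Bloch–Kato conjecture implies the Beilinson–Lichtenbaum conjecture [SV2].

**Corollary E.** *The Beilinson–Hodge conjecture over $\overline{\mathbb Q}$ implies the following three conjectures.*

1. *Beilinson–Soulé vanishing: $H^i_M(F,n)=0$ for $i\le0<n$ and every field $F$ of characteristic zero.*
2. *Rigidity: $H^1_M(\overline{\mathbb Q},n)\cong H^1_M(F,n)$ for $n\ge2$ and every field $F\supset\overline{\mathbb Q}$. In particular $K_3^{\rm ind}(\mathbb C)_{\mathbb Q}=K_3^{\rm ind}(\overline{\mathbb Q})_{\mathbb Q}$.*
3. *Bloch's conjecture that the norm $SK_1(C)\to\overline{\mathbb Q}^{\times}$ has torsion kernel for every smooth connected projective curve $C/\overline{\mathbb Q}$.*

Write $M\langle q\rangle=M(q)[q]$. An effective motive is *connective* if it is represented by a complex of Nisnevich sheaves with transfers in homological degrees $\ge0$. The main ingredient of Theorem D is the following.

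**Theorem F.** *Let $k$ have characteristic zero, and let $M\in DM^{\rm eff}_{gm}(k,\mathbb Q)$ be connective. For some $q\geq 0$, the motive $M\langle q\rangle$ is a direct summand of $M(U)$ with $U$ a smooth affine $k$-scheme.*

The counterexamples do not affect the classical Hodge conjecture or the conjecture of de Jeu and Lewis at the generic point. Indeed, $\omega=d\log x\wedge d\log(xw-y+t)$ on a dense open subset of $S$.

## 2. Conventions

Motives and motivic cohomology have rational coefficients. Schemes are separated and of finite type unless stated otherwise. A unit $a$ has a class $\{a\}\in H^1_M(-,1)$ and a class $(a)$ in Betti or geometric étale cohomology.

We use the following standard facts [MVW, Vo]. A smooth divisor $D$ in a smooth variety $X$ gives an exact sequence
$$H^i_M(X,n)\to H^i_M(X\setminus D,n)\xrightarrow{\partial}H^{i-1}_M(D,n-1)\to H^{i+1}_M(X,n),$$
compatible with smooth pullback and cycle maps. One has $M(X\times\mathbb G_m)=M(X)\oplus M(X)\langle1\rangle$. Extension of the base field is injective on motivic cohomology, by norms and specialization.

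**Lemma 2.1.** *Let $X/k_0$ be smooth, and let $t\in K\supset k_0$ be transcendental over $k_0$. Let $c_j\in k_0$ be distinct, and let $\alpha_j\in H^i_M(X,n)$. If $\sum_j\alpha_j\cdot\{t-c_j\}=0$ on $X_K$, then every $\alpha_j$ is zero.*

*Proof.* The relation already holds over $k_0(t)$. Take its residue at $t=c_j$. ∎

Nonzero products with zero regulator are a known phenomenon; see [RS]. We will turn them into obstructions to lifting Hodge classes.

For $k\subset\mathbb C$, let $R:DM_{gm}(k,\mathbb Q)\to D^b({\rm MHS})$ be the covariant Hodge realization. It is a triangulated tensor functor [Hu]. The regulator of a motive $M$ is
$$H^i_M(M,n)=\mathrm{Hom}(M,\mathbb Q(n)[i])\xrightarrow{\ R\ }\mathrm{Hom}(RM,\mathbb Q(n)[i])=:H^i_{\mathcal H}(M,n).$$
There is an exact sequence [Be]
$$0\to\mathrm{Ext}^1_{\rm MHS}(\mathbb Q(-n),H^{i-1}(M))\to H^i_{\mathcal H}(M,n)\to\mathrm{Hom}_{\rm MHS}(\mathbb Q(-n),H^i(M))\to0. \tag{1}$$
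For smooth $X$ and $i\le n+1$, the Hodge structure $H^{i-1}(X,\mathbb Q(n))$ has weights $\le0$. So in this range $H^i_{\mathcal H}(X,n)$ injects into Deligne–Beilinson cohomology, and either target may be used in Theorem D.

The statement $\mathrm{BH}_n(M)$ makes sense for every geometric motive, and it passes to direct summands. By the cancellation theorem,
$$\mathrm{BH}_n(M)\iff\mathrm{BH}_{n+q}(M\langle q\rangle). \tag{2}$$

## 3. The counterexamples

### Proof of Theorem A

We treat the Hodge and Tate statements together. Let $E/k_0$ be an elliptic curve with a rational point $P$ of infinite order. Choose Weierstrass coordinates with $\pm P=(0,c_\pm)$. Then $c_+\ne c_-$. On $C=E\setminus\{O\}$, the function $x$ has divisor $[P]+[-P]$, and $\mathrm{Pic}(C)=E(k_0)$.

Let $t\in K\supset k_0$ be transcendental over $k_0$. Over $K$, put
$$h=xw-y+t,\qquad S=\{h\ne0\}\subset C\times\mathbb A^1_w .$$
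The fibres $A_\pm$ of $S\to C$ over $\pm P$ are affine lines, and $h|_{A_\pm}=t-c_\pm$. Put $C^\circ=C\setminus\{\pm P\}$. Using $h$ as a coordinate gives
$$V:=S\setminus(A_+\cup A_-)\cong C^\circ\times\mathbb G_m .$$
Write $H^*$ for Betti cohomology if $K=\mathbb C$, and for geometric $\ell$-adic cohomology if $K$ is finitely generated.

*The Hodge or Tate class.* The classes of $A_\pm$ in $H^2(S)(1)$ vanish, since they come from $H^2(C)(1)=0$. Also $H^1(A_\pm)=0$. The Gysin sequence therefore gives an isomorphism of mixed Hodge structures, or of Galois modules,
$$H^2(S)\xrightarrow{\ \sim\ }H^2(V)=H^1(C^\circ)\otimes H^1(\mathbb G_m). \tag{3}$$
The class $(x)$ is nonzero, because it has nonzero residue at $P$. Thus $(x)\cup(h)$ defines a nonzero Hodge or Tate class in $H^2(S)(2)$. Over $\mathbb C$ it is represented by $d\log x\wedge d\log h=dx\wedge dw/h$.

*The cycle map is zero.* Since $P$ has infinite order, the units on $C^\circ_K$ are generated by $K^\times$ and $x$. So every $\xi\in H^2_M(S,2)$ satisfies
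$$\xi|_V=\eta+\{c,h\}+m\{x,h\},\qquad \eta\in H^2_M(C^\circ_K,2),\quad c\in K^\times\otimes\mathbb Q,\quad m\in\mathbb Q .$$
The residues of $\xi|_V$ along $A_\pm$ vanish. Hence
$$\partial_{\pm P}\,\eta=-m\{t-c_\pm\}.$$
The localization sequence of $C^\circ\subset C$ now gives
$$m\,[P]\cdot\{t-c_+\}+m\,[-P]\cdot\{t-c_-\}=0\quad\text{in }H^3_M(C_K,2).$$
By Lemma 2.1, $m[P]=0$ in $E(k_0)\otimes\mathbb Q$, so $m=0$. The class of $\eta$ vanishes because $H^2(C^\circ)=0$. The class of $\{c,h\}$ vanishes because $c$ is constant. By (3), $\mathrm{cl}(\xi)=0$.

*The fields.* In characteristic zero, take $k_0=\mathbb Q$, the curve $y^2=x^3+x+1$, and $P=(0,1)$. Since $x(2P)=1/4$, the Nagell–Lutz theorem shows that $P$ has infinite order.

A finitely generated field of characteristic $p$ that is neither finite nor global contains $\mathbb F_p(s,t)$. Take $k_0=\mathbb F_p(s)$. Elliptic curves of positive rank over this field exist for every $p$ [Ul].

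*Higher weights.* On $S\times\mathbb G_m^{n-2}\times\mathbb A^{d-n}$, multiply the class above by the classes of the $n-2$ torus coordinates. If the product were in the image of the cycle map, taking $n-2$ residues would put the original class in the image. ∎

### Proof of Theorem B for $n\ge3$

Let $S$ be the complex surface of Theorem A. It is a smooth divisor in $W=\{h\neq0\}\subset\mathbb A^3$. The coordinates $(h,x,w)$ identify $W$ with $\mathbb G_m\times\mathbb A^2$, so $H^3(W)=H^4(W)=0$. The residue is therefore an isomorphism
$$\mathrm{Hdg}^3(W\setminus S)\cong\mathrm{Hdg}^2(S).$$
Residues of motivic classes are motivic, so $\mathrm{BH}_3(W\setminus S)$ fails. By (2), $\mathrm{BH}_n$ fails for the hypersurface complement
$$\Omega=(W\setminus S)\times\mathbb G_m^{n-3}\times\mathbb A^{d-n}\subset\mathbb A^d.$$

Let $U_0\subset X$ be an affine neighbourhood of a closed point $p$. Choose a finite surjection $\pi:U_0\to\mathbb A^d$. After a translation, $\pi(p)\in\Omega$. The transfer makes $M(\Omega)$ a direct summand of $M(\pi^{-1}\Omega)$. Thus $\mathrm{BH}_n$ fails for the affine neighbourhood $\pi^{-1}\Omega\subset U_0$ of $p$. ∎

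### Proof of Theorem B for $n=2$

Again let $U_0$ be an affine neighbourhood of $p$, and let $\bar X$ be a smooth projective compactification of $U_0$. The space $\mathrm{Pic}^0(\bar X)_{\mathbb Q}$ is infinite-dimensional, and restriction to $U_0$ has finite-dimensional kernel. So $U_0$ carries a nontorsion line bundle $L$ whose class in $H^2(U_0,\mathbb Q)$ is zero.

*Construction.* Choose finite-dimensional spaces $\Lambda\subset\Gamma(L)$ and $\Lambda'\subset\Gamma(L^{-1})$ that define immersions of $U_0$. By Bertini, general sections $a\in\Lambda$ and $a'\in\Lambda'$ have distinct smooth irreducible zero divisors $A,A'$ avoiding $p$.

The linear system of functions $a'\Lambda+a\Lambda'$ has base locus $A\cap A'$, of codimension at least two. It defines an immersion off $A$. By Bertini, its members in a dense open set have irreducible zero locus avoiding $p$.

Choose $u\in a'\Lambda$ and $v\in a\Lambda'$ with $u+v$ in this open set. Then $tu+v$ lies in it for all but finitely many $t\in\mathbb C$. Choose such a $t$ that is transcendental over a finitely generated field of definition of $(U_0,L)$.

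Let $Z_1,Z_2$ be the reduced zero loci of $u+v$ and $tu+v$. They are irreducible, so both have class zero in $\mathrm{Pic}(U_0)_{\mathbb Q}$. Put
$$U=U_0\setminus(Z_1\cup Z_2),\qquad V=U\setminus(A\cup A'),\qquad g=aa',\qquad h=\frac{tu+v}{u+v}.$$
Then $U$ is an affine neighbourhood of $p$. In $U$, the divisors $A$ and $A'$ are disjoint. The unit $h$ equals $t$ on $A$ and $1$ on $A'$.

*The Hodge class.* The connected divisors $A\cap U$ and $A'\cap U$ have zero cohomology class, so $H^2(U)\to H^2(V)$ is injective. The residues of $(g)\cup(h)$ along them are Betti classes of constants, hence zero. Therefore $(g)\cup(h)$ extends to a class $\omega\in\mathrm{Hdg}^2(U)$.

*The obstruction.* Suppose $\omega=\mathrm{cl}(\xi)$. Then $\eta=\{g,h\}-\xi|_V$ has zero Betti class. Remove from $U_0$ a closed set of codimension at least two, obtaining $U_1\supset V$ in which the components of the complement of $V$ are smooth and disjoint.

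The residues of $\eta$ along $A$ and $A'$ are $\{t\}$ and $0$. Its residues along the $Z_j$ are rational multiples of units with zero Betti class, hence constants. Since $[Z_j]=0$, localization gives
$$[L]\cdot\{t\}=0\quad\text{in }H^3_M(U_1,2).$$
Restriction $H^3_M(U_0,2)\to H^3_M(U_1,2)$ is injective, by localization and the vanishing of $CH^0(-,1)$. This contradicts Lemma 2.1. ∎

## 4. Smooth models for cones

From now on $k$ has characteristic zero. For a closed immersion $Z\subset Y$ of smooth affine schemes with ideal $I$, put
$$D(Y,Z)=\operatorname{Spec}\mathcal O(Y)[s,I/s],\qquad M(Y,Z)=\mathrm{Cone}(M(Z)\to M(Y)).$$
This deformation space is smooth over $\mathbb A^1_s$. It equals $Y\times\mathbb G_m$ where $s\neq0$, and its fibre at $s=0$ is the normal bundle $N$ of $Z$. It is functorial for morphisms of pairs. Asok, Dubouloz and Østvær used these spaces as models for $\mathbb P^1$-suspensions [ADØ].

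**Lemma 4.1.** *One has $M(D(Y,Z))\cong M(Y)\oplus M(Y,Z)\langle1\rangle$. The same formula holds for total complexes of commutative cubes of pairs.*

*Proof.* Write $D=D(Y,Z)$. There are natural maps of pairs
$$(Y,Z)\times\{1\}\longrightarrow(Y,Z)\times\mathbb G_m\longrightarrow(D,Z\times\mathbb A^1).$$
The subscheme $Z\times\mathbb A^1$ meets $N$ transversally in the zero section. By purity, the map
$$\mathrm{Cone}\big(M(Z\times\mathbb G_m)\to M(Z\times\mathbb A^1)\big)\longrightarrow\mathrm{Cone}\big(M(Y\times\mathbb G_m)\to M(D)\big)$$
is the isomorphism $M(Z)(1)[2]\to M(N)(1)[2]$. Hence the second map of pairs induces an isomorphism of relative motives.

The cone of the first map of pairs is $M(Y,Z)\langle1\rangle$. By homotopy invariance, the cone of the composite is $\mathrm{Cone}(M(Y)\to M(D))$. Finally, the projection $D\to Y$ splits $Y\times\{1\}\to D$. The comparison maps are all induced by natural maps of schemes, so the argument applies to cubes. ∎

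### Proof of Theorem C

Let $Y=\mathbb G_m^2$, with coordinates $y,z$, and let $\Gamma=\{y+z=1\}\subset Y$. Define
$$T_t=D\big(Y,\ \Gamma\sqcup\{(2,t)\}\big).$$
This is a smooth affine threefold containing $\mathbb G_m^3$ as a dense open subset.

We have $M(Y)=\mathbb Q\oplus\mathbb Q\langle1\rangle^2\oplus\mathbb Q\langle2\rangle$. The motive of $\Gamma$ maps isomorphically onto the first two terms. Its component in the last term is $\{y,1-y\}=0$. Lemma 4.1 gives
$$M(T_t)\cong M(Y)\oplus N_t\langle1\rangle,\qquad N_t=\mathrm{Cone}\big(\{2,t\}:\mathbb Q\to\mathbb Q\langle2\rangle\big).$$

The conjecture holds for $Y$. The only cohomology groups of $N_t$ are $H^1=\mathbb Q(0)$ and $H^2=\mathbb Q(-2)$. So the only remaining condition is $\mathrm{BH}_2(N_t)$. It says that the identity of $\mathbb Q\langle2\rangle$ extends to $N_t$, or equivalently that $\{2,t\}=0$ in $K_2(\mathbb C)_{\mathbb Q}$.

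This holds for algebraic $t$, because $K_2$ of a number field is torsion [Ga]. It fails for transcendental $t$, by Lemma 2.1. ∎

## 5. Proof of Theorem F

We work in $DM=DM^{\rm eff}_-(k,\mathbb Q)$ and use three standard facts.

- Geometric motives are compact. Maps from them commute with filtered colimits of complexes of sheaves with transfers in homological degrees $\geq 0$.
- Connective motives form the nonnegative part of the homotopy $t$-structure. They are closed under cones and extensions.
- $DM$ is also the $\mathbb A^1$-localization of the derived category of rational $h$-sheaves on all $k$-schemes [Vo, Theorem 4.1.12]. Thus singular and simplicial schemes have motives, compatibly with products and $h$-descent. For a finite group $G$ acting on an affine scheme $W$, the free rational $h$-sheaf on $W/G$ is the sheaf of coinvariants of the one on $W$.

Let $\mathcal S$ be the class of effective geometric motives satisfying the conclusion of Theorem F. If a twist $q$ works, so does $q+1$, by taking the product with $\mathbb G_m$. So $\mathcal S$ is closed under sums and summands, and $M\in\mathcal S$ if and only if $M\langle1\rangle\in\mathcal S$.

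We will show that $\mathcal S$ is closed under cones. We first treat cones of geometric maps, and then reduce arbitrary morphisms to geometric maps using symmetric powers.

**Lemma 5.1.** *Let $(Y_J)_{J\subset\{1,\dots,r\}}$ be a commutative cube of smooth affine schemes, with maps $Y_J\to Y_{J'}$ for $J'\subset J$. Its total complex, with $M(Y_J)$ in homological degree $|J|$, lies in $\mathcal S$.*

*Proof.* Use induction on $r$; the case $r=0$ is clear. View the cube as a map $Z_\bullet\to Y_\bullet$ of $(r-1)$-cubes, where $Z_J=Y_{J\cup\{r\}}$.

By induction on $|J|$, choose finite-dimensional subspaces $B_J\subset\mathcal O(Z_J)$ that generate the algebra and contain the pullbacks of $B_{J'}$ for all $J'\subset J$. The schemes $Y'_J=Y_J\times\operatorname{Spec}\operatorname{Sym}B_J$ form a cube, and $Z_\bullet\to Y'_\bullet$ is a termwise closed immersion. Replacing $Y_\bullet$ by $Y'_\bullet$ does not change the total motive.

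By Lemma 4.1, this motive twisted by $\langle1\rangle$ is a summand of the total motive of the $(r-1)$-cube $D(Y'_\bullet,Z_\bullet)$. ∎

**Lemma 5.2.** *Let $W_\bullet\to Y$ be an augmented simplicial scheme with $Y$ smooth and affine. Every geometric summand of $\mathrm{Cone}(M(W_\bullet)\to M(Y))$ lies in $\mathcal S$.*

*Proof.* Every scheme has an $h$-cover by a smooth affine scheme. The usual construction of hypercovers, one skeleton at a time, therefore replaces $W_\bullet$ by a simplicial scheme over it with smooth affine terms and the same motive.

By compactness, our summand is a summand of a truncation
$$M(W_q)\to\cdots\to M(W_0)\to M(Y). \tag{4}$$
Barycentric subdivision turns (4) into a cube. Explicitly, put $Y_\emptyset=Y$. For $J=\{p_0<\dots<p_m\}\subset\{0,\dots,q\}$, put
$$Y_J=\coprod_{[p_0]\hookrightarrow\cdots\hookrightarrow[p_m]}W_{p_m},$$
where the injections preserve order. The cube maps omit entries of a chain, using a face map when the last entry is omitted.

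The terms with $J\neq\emptyset$ form the bar construction for the homotopy colimit of the $q$-truncated semisimplicial object $M(W_\bullet)$. That homotopy colimit is also computed by $M(W_q)\to\cdots\to M(W_0)$. So the total motive of the cube is (4), and Lemma 5.1 applies. ∎

Write $\varepsilon:M(X)\to\mathbb Q$ for the structure map of any scheme $X$. For $Y$ smooth and affine, put $\Sigma^dY=Y^d/\mathfrak S_d$. Let
$$\lambda:M(\Sigma^dY)\to M(Y)$$
be induced by the sum of the projections $Y^d\to Y$.

For smooth $Z$, morphisms $\gamma:Z\to\Sigma^dY$ correspond naturally to effective finite correspondences of degree $d$ from $Z$ to $Y$ [SV1, Theorem 6.8]. The map of $h$-sheaves induced by the correspondence is $\lambda\circ\gamma$.

**Lemma 5.3.** *Let $Z,Y$ be nonempty smooth affine schemes, and let $\varphi:M(Z)\to M(Y)$ satisfy $\varepsilon\varphi=0$. After multiplying $\varphi$ by a positive integer, there are a simplicial smooth affine scheme $Z_\bullet$, augmentations*
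$$p:Z_\bullet\to Z,\qquad\gamma:Z_\bullet\to\Sigma^dY,$$
*and a zero-cycle $c:\mathbb Q\to M(Y)$, such that $M(p)$ is split surjective and*
$$\lambda\, M(\gamma)=(\varphi+c\varepsilon)\,M(p). \tag{5}$$

*Proof. Step 1: effective correspondences.* For each component $Y_j$ of $Y$, choose a finite surjection $\pi_j$ onto an affine space. Put $b_j=\pi_j^*[0]$ and $b=\sum b_j$. Let $L=\mathbb Z_{tr}(Y)$. Let $F\subset L$ be the subsheaf of monoids consisting of correspondences that become effective after adding a multiple of $b$. Then $L(T)$ is the group completion of $F(T)$ for every smooth $T$.

Write $(\mathrm{Sing}\,F)(T)=F(T\times\Delta^\bullet)$. We claim that its monoid of connected components is a group. Assume $T$ connected, and let $\alpha$ be an effective correspondence of degree $m$ from $T$ to $Y_j$. Then $\pi_j^*\pi_{j*}\alpha-\alpha$ is effective. Scaling the affine space gives a homotopy through effective correspondences from $\pi_j^*\pi_{j*}\alpha$ to $mb_j$. Since $b_j$ is invertible in $F(T)$, the claim follows.

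A simplicial commutative monoid whose $\pi_0$ is a group is weakly equivalent to its degreewise group completion [Qu]. Hence $\mathrm{Sing}\,F\to\mathrm{Sing}\,L$ is a sectionwise weak equivalence.

*Step 2: representing $\varphi$.* With integral coefficients, morphisms $M(Z)\to M(Y)$ form the group $\mathbb H^0_{\rm Nis}(Z,C_*L)$ [MVW, Lecture 14]. This is the set of maps $Z\to\mathrm{Sing}\,L$ in the Nisnevich-local homotopy category. By Step 1, a multiple of $\varphi$ is therefore represented by maps of simplicial sheaves
$$Z\longleftarrow\mathcal X\xrightarrow{\ f\ }\mathrm{Sing}\,F,$$
where the left arrow is a local weak equivalence.

The functor $\mathrm{Sing}$ has a left adjoint $|\cdot|$. There are natural $\mathbb A^1$-weak equivalences $v:|\mathcal X|\to\mathcal X$ and $u:F\to\mathrm{Sing}\,F$ [MV, §2.3]. The counit $e:|\mathrm{Sing}\,F|\to F$ satisfies $e|u|=v$. Thus $ue|u|=uv=v|u|$. Since $|u|$ is an $\mathbb A^1$-weak equivalence, $ue=v$ in the $\mathbb A^1$-homotopy category.

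It follows that $ue|f|=fv$ in that category. So the same morphism of motives is represented by
$$Z\longleftarrow|\mathcal X|\xrightarrow{\ e|f|\ }F\subset L,$$
where the left arrow is an $\mathbb A^1$-weak equivalence.

*Step 3: finiteness.* Resolve $|\mathcal X|$ by a simplicial object whose terms are possibly infinite disjoint unions of connected smooth affine schemes. This is a filtered union of simplicial subschemes with finitely many components in each degree. Since $M(Z)$ is compact, one of these, $Z_\bullet$, has $M(Z_\bullet)\to M(Z)$ split surjective.

The map $Z_\bullet\to F$ is a section on $Z_0$ whose two pullbacks to $Z_1$ agree. It has degree zero on each component, because $\varepsilon\varphi=0$. For large $N$, adding $c=Nb$ makes it effective of constant degree $d=N\deg b$. It then defines $\gamma:Z_\bullet\to\Sigma^dY$ satisfying (5). ∎

The map $M(\gamma)$ depends nonlinearly on $\varphi$. In the next proof, one twist of the source removes the nonlinear terms.

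**Proposition 5.4.** *If $f:A\to B$ is a morphism with $A,B\in\mathcal S$, then $\mathrm{Cone}(f)\in\mathcal S$.*

*Proof.* Choose $q$ and nonempty smooth affine schemes $X,Y$ such that $A\langle q\rangle$ is a summand of $M(X)$ and $B\langle q+1\rangle$ is a summand of $M(Y)$. Put $Z=X\times\mathbb G_m$. Extend $f\langle q+1\rangle$ by zero to
$$\varphi:M(Z)=M(X)\oplus M(X)\langle1\rangle\longrightarrow M(Y).$$
The class $\varepsilon\varphi\in H^0_M(Z,0)$ is a locally constant function vanishing on $X\times\{1\}$. Hence $\varepsilon\varphi=0$.

The map $\varphi$ factors through $\mathrm{id}_{M(X)}\otimes\{s\}$, where $s$ is the coordinate on $\mathbb G_m$. Since $\{s,s\}=0$ rationally, the diagonal $\Delta_Z$ satisfies
$$(\varphi\otimes\varphi)\,\Delta_Z=0. \tag{6}$$

Multiplying $f$ by a positive integer does not change its cone, so we may apply Lemma 5.3. Put
$$\theta=M(\gamma):M(Z_\bullet)\to M(\Sigma^dY),\qquad\psi=(\varphi,\varepsilon)M(p):M(Z_\bullet)\to M(Y)\oplus\mathbb Q .$$
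The map $\varepsilon$ vanishes on $M(X)\langle1\rangle$, and $M(p)$ is split surjective. So $\mathrm{Cone}(f)\langle q+1\rangle$ is a summand of $\mathrm{Cone}(\psi)$.

*Claim: each of $\theta$ and $\psi$ factors through the other.*

By (5) and the identity $\varepsilon\theta=\varepsilon M(p)$, we have $\psi=(\lambda-c\varepsilon,\varepsilon)\theta$.

For the other direction, let $\mathrm{tr}:M(\Sigma^dY)\to M(Y^d)$ be the split injection induced by $\sum_{\sigma\in\mathfrak S_d}\sigma$. For a partition $\pi$ of $\{1,\dots,d\}$ into $|\pi|$ blocks, let $\delta_\pi:Y^{|\pi|}\to Y^d$ be the corresponding diagonal. There are integers $\mu_\pi$ such that
$$\mathrm{tr}=\sum_\pi\mu_\pi\,\delta_\pi\,\lambda^{\otimes|\pi|}\,\Delta^{(|\pi|)}, \tag{7}$$
where $\Delta^{(r)}$ denotes the $r$-fold diagonal.

To check (7), precompose with the split surjection $M(Y^d)\to M(\Sigma^dY)$. Consider the maps
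$$(y_1,\dots,y_d)\mapsto(y_{i(1)},\dots,y_{i(d)}),$$
where $i$ is a self-map of $\{1,\dots,d\}$. The term $\delta_\pi\lambda^{\otimes|\pi|}\Delta^{(|\pi|)}$ is their sum over all $i$ that are constant on the blocks of $\pi$. The left side is their sum over all injective $i$. So (7) is Möbius inversion on the lattice of partitions.

By (5), (7) and naturality of diagonals,
$$\mathrm{tr}\circ\theta=\sum_\pi\mu_\pi\,\delta_\pi\,(\varphi+c\varepsilon)^{\otimes|\pi|}\,\Delta_Z^{(|\pi|)}\,M(p).$$
Expand the tensor powers. Terms with at least two factors $\varphi$ vanish by (6). Terms with exactly one factor through $\varphi M(p)$. Terms with none factor through $\varepsilon M(p)$. Since $\mathrm{tr}$ is split injective, $\theta$ factors through $\psi$. This proves the claim.

By the claim, automorphisms of the target carry the map $(\psi,\theta)$ to $(\psi,0)$ and to $(0,\theta)$. Therefore
$$\mathrm{Cone}(\psi)\oplus M(\Sigma^dY)\cong\mathrm{Cone}(\theta)\oplus M(Y)\oplus\mathbb Q. \tag{8}$$

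Let $W_\bullet=Z_\bullet\times_{\Sigma^dY}Y^d$. In characteristic zero, finite quotients commute with base change, so $W_\bullet/\mathfrak S_d=Z_\bullet$. Taking coinvariants exhibits $\mathrm{Cone}(\theta)$ as a summand of $\mathrm{Cone}(M(W_\bullet)\to M(Y^d))$.

By (8), the geometric motive $\mathrm{Cone}(f)\langle q+1\rangle$ is now a summand of
$$\mathrm{Cone}\big(M(W_\bullet)\to M(Y^d\sqcup Y\sqcup\operatorname{Spec}k)\big).$$
Lemma 5.2 finishes the proof. ∎

**Proof of Theorem F.** Resolve $M$ by a complex in homological degrees $\ge0$ whose terms are sums of sheaves $\mathbb Q_{tr}(X)$, with $X$ smooth and affine. This complex is a filtered union of bounded subcomplexes with finitely many such summands. By compactness, $M$ is a summand of a complex
$$\mathbb Q_{tr}(X_r)\to\cdots\to\mathbb Q_{tr}(X_0).$$
For $r>0$, this is the cone of a map from a shorter complex of the same kind to $M(X_0)$. Induction on $r$ and Proposition 5.4 show that it lies in $\mathcal S$. ∎

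## 6. Surjectivity is equivalent to injectivity

### Proof of Theorem D

**1 ⇒ 3.** By Theorem F and formula (2), $\mathrm{BH}_n(N)$ holds for every connective geometric motive $N$.

Let $\alpha\in H^i_M(X,n)$ have zero regulator, and put $j=n+1-i\ge0$. Form the triangle
$$\mathbb Q\langle n\rangle\xrightarrow{\ \iota\ }N\longrightarrow M(X)[j]\xrightarrow{\ \alpha[j]\ }\mathbb Q\langle n\rangle[1].$$
The motive $\mathbb Q\langle n\rangle$ is connective, being a summand of $M(\mathbb G_m^n)$. So is $M(X)[j]$, and hence so is $N$.

Since $R(\alpha)=0$, the realization of the triangle splits. Thus there is $\omega\in\mathrm{Hdg}^n(N)$ with $\iota^*\omega=1$. Choose $\xi:N\to\mathbb Q\langle n\rangle$ with class $\omega$. The endomorphism $\xi\iota\in\mathrm{End}(\mathbb Q\langle n\rangle)=\mathbb Q$ has realization $1$, so it equals $1$. Therefore the triangle splits, and $\alpha=0$.

**3 ⇒ 2** is immediate.

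**2 ⇒ 1.** By Theorem F and cancellation, the regulator is injective on $H^{n+1}_M(N,n)$ for every connective geometric motive $N$.

Let $U$ be smooth and affine. The case $n=0$ is clear, so assume $n\geq1$. Choose a smooth projective compactification with simple normal crossings boundary. On each connected component of each $n$-fold intersection of boundary divisors, choose a $k$-point lying on no other boundary divisor.

At each point, composing $n$ Gysin boundary maps gives a morphism $\mathbb Q\langle n\rangle\to M(U)$ that induces the iterated residue on cohomology. Together they give a triangle
$$\mathbb Q\langle n\rangle^{\oplus r}\xrightarrow{\ \rho\ }M(U)\longrightarrow N\xrightarrow{\ \delta\ }\mathbb Q\langle n\rangle^{\oplus r}[1]$$
with $N$ connective.

Iterated residues are injective on $\mathrm{Gr}^W_{2n}H^n(U)$ [De, §3.2]. A copy of $\mathbb Q(-n)$ in $H^n(U)$ meets $W_{2n-1}$ trivially. Hence $\rho^*$ is injective on $\mathrm{Hdg}^n(U)$.

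Given $\omega\in\mathrm{Hdg}^n(U)$, use (1) to lift it to $\tilde\omega:RM(U)\to\mathbb Q\langle n\rangle$. The composite $\tilde\omega R(\rho)$ is a row of rational numbers. It therefore equals $R(a)$ for a morphism $a:\mathbb Q\langle n\rangle^{\oplus r}\to\mathbb Q\langle n\rangle$.

The class $a[1]\circ\delta\in H^{n+1}_M(N,n)$ has regulator
$$\tilde\omega[1]\circ R(\rho[1]\circ\delta)=0.$$
By injectivity it vanishes. So $a=\xi\rho$ for some $\xi\in H^n_M(U,n)$. Then $\rho^*\mathrm{cl}(\xi)=\rho^*\omega$, and hence $\mathrm{cl}(\xi)=\omega$. ∎

### Proof of Corollary E

Apply statement 3 of Theorem D with $k=\overline{\mathbb Q}$. Let $X/k$ be smooth and connected.

For $i\le0<n$, sequence (1) gives $H^i_{\mathcal H}(X,n)=0$. Hence $H^i_M(X,n)=0$.

For $n\ge2$, the weights of $H^1(X)$ are less than $2n$. So (1) gives $H^1_{\mathcal H}(X,n)=\mathrm{Ext}^1_{\rm MHS}(\mathbb Q(-n),\mathbb Q)$. Restriction to a $k$-point is injective on this group, and therefore also on $H^1_M(X,n)$. It is a retraction onto $H^1_M(k,n)$, so it is an isomorphism.

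Every field containing $k$ is a filtered colimit of smooth $k$-algebras. Passing to the colimit proves the first two statements for such fields. Injectivity under field extension gives the first statement for all fields of characteristic zero.

Finally, let $C$ be a smooth connected projective curve. Then $SK_1(C)_{\mathbb Q}=H^3_M(C,2)$. By (1), pushforward is an isomorphism $H^3_{\mathcal H}(C,2)\to H^1_{\mathcal H}(\operatorname{Spec}k,1)$. So an element of $H^3_M(C,2)$ with zero norm has zero regulator, and therefore vanishes. ∎

## References

[ADØ] A. Asok, A. Dubouloz, P. A. Østvær, *Geometric models for algebraic suspensions*, arXiv:2112.08241.

[AK] D. Arapura, M. Kumar, *Beilinson–Hodge cycles on semiabelian varieties*, arXiv:0808.2990; *Beilinson–Tate cycles on semiabelian varieties*, arXiv:0909.2670.

[AS1] M. Asakura, S. Saito, *Estimate of dimension of Noether–Lefschetz locus for Beilinson–Hodge cycles on open complete intersections*, arXiv:math/0304088.

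[AS2] M. Asakura, S. Saito, *On Beilinson's Hodge and Tate conjectures for open complete intersections*, arXiv:math/0203148.

[Be] A. Beilinson, *Notes on absolute Hodge cohomology*, Contemp. Math. 55 (1986), 35–68.

[Ch] A. Chatzistamatiou, *On the Beilinson–Hodge conjecture for $H^2$ and rational varieties*, arXiv:1104.4976.

[De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[dJL] R. de Jeu, J. D. Lewis, *Beilinson's Hodge conjecture for smooth varieties*, arXiv:1104.4364.

[Ga] H. Garland, *A finiteness theorem for $K_2$ of a number field*, Ann. of Math. 94 (1971).

[Hu] A. Huber, *Realization of Voevodsky's motives*, J. Algebraic Geom. 9 (2000); corrigendum, 13 (2004).

[Ja] U. Jannsen, *Mixed Motives and Algebraic K-Theory*, Lecture Notes in Math. 1400, 1990.

[LF] P. Lima-Filho, *Multiplicative properties of the current transform regulator*, arXiv preprint, 2023.

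[MV] F. Morel, V. Voevodsky, *$\mathbb A^1$-homotopy theory of schemes*, Publ. Math. IHÉS 90 (1999).

[MVW] C. Mazza, V. Voevodsky, C. Weibel, *Lecture Notes on Motivic Cohomology*, Clay Math. Monographs 2, 2006.

[Qu] D. Quillen, *On the group completion of a simplicial monoid*, Appendix Q in E. Friedlander, B. Mazur, *Filtrations on the homology of algebraic varieties*, Mem. Amer. Math. Soc. 529 (1994).

[RS] A. Rosenschon, M. Saito, *Cycle map for strictly decomposable cycles*, Amer. J. Math. 125 (2003).

[Sa] M. Saito, *Hodge-type conjecture for higher Chow groups*, arXiv:math/0201113.

[SV1] A. Suslin, V. Voevodsky, *Singular homology of abstract algebraic varieties*, Invent. Math. 123 (1996).

[SV2] A. Suslin, V. Voevodsky, *Bloch–Kato conjecture and motivic cohomology with finite coefficients*, in *The Arithmetic and Geometry of Algebraic Cycles*, Kluwer, 2000.

[Ul] D. Ulmer, *Elliptic curves with large rank over function fields*, Ann. of Math. 155 (2002).

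[Vo] V. Voevodsky, *Triangulated categories of motives over a field*, in *Cycles, Transfers, and Motivic Homology Theories*, Ann. of Math. Studies 143, 2000.
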